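\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[Optimizers on compact three-manifolds]{The Sobolev inequality for vector fields has optimizers on compact three-manifolds with or without boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Frank and Loss proved that the conformally invariant Sobolev inequality for the curl has an optimizer on $\R^3$ or, equivalently, on the round sphere. We show that it has an optimizer on every compact oriented Riemannian three-manifold on which it holds, with or without boundary. This includes all smooth, bounded, simply connected domains in $\R^3$. Minimizing sequences are relatively compact except on the sphere and the ball, where they are so up to conformal maps. The main ingredient is an inequality of positive mass type which can be applied without knowing the optimizers on these two spaces. We also extend the Euclidean theorem to differential forms of any degree, in any dimension $m$ and for all $1<p<m$.
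\end{abstract}

\maketitle

\section{Introduction and main results}

The Sobolev inequality
\begin{equation}\label{eq:intro}
\|\nabla\wedge A\|_{3/2}^{3/2}\geq S\,\inf_\phi\|A-\nabla\phi\|_3^{3/2}
\end{equation}
controls a vector potential on $\R^3$, up to a choice of gauge, by its magnetic field. It arose in the work of Frank and Loss \cite{FrLo2} on zero modes of the Dirac operator. In \cite{FrLo1} they proved that minimizing sequences for the best constant $S$ are relatively compact up to translations and dilations, so that $S$ is attained. They also suggested studying the problem on Riemannian manifolds, and for differential forms with general exponents.

Mederski and Szulkin proved the analogous existence theorem on $\R^3$ with $\nabla\wedge A\in L^p$, first for $p=2$ \cite{MeSz1} and then for all $1<p<3$ \cite{MeSz2}. The optimizers in \eqref{eq:intro} are not known. The Loss--Yau field, which was the original candidate, was ruled out by Wang and Zhang \cite{WaZh1}; see \cite{BiMe} for explicit counterexamples. Mederski \cite{Me} classified the optimizers within two axisymmetric classes. The sharp inequality in \cite{WaZh2} is a different one, with the helicity on the right side.

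Both sides of \eqref{eq:intro} are conformally invariant, so the theorem of Frank and Loss is a statement about the round sphere $\Sph^3$. Our purpose is to prove it with $\Sph^3$ replaced by a general compact three-manifold.

Throughout, $M$ is a smooth, compact, connected, oriented Riemannian three-manifold, whose boundary is smooth and may be empty. We identify vector fields with one-forms and set
$$
\mathcal Y(M):=\{A\in L^3(\Lambda^1M):\ dA\in L^{3/2}(\Lambda^2M)\},
\qquad
\tn{A}_3:=\inf_{\phi\in W^{1,3}(M)}\|A-d\phi\|_3 .
$$
The norm in $\mathcal Y(M)$ is $\|A\|_3+\|dA\|_{3/2}$, and no boundary condition is imposed. We consider
\begin{equation}\label{eq:defs}
S(M):=\inf_{A\in\mathcal Y(M),\ \tn{A}_3\neq0}\frac{\|dA\|_{3/2}^{3/2}}{\tn{A}_3^{3/2}} .
\end{equation}
This number depends only on the conformal class of the metric, and $S(\Sph^3)=S$. It is positive if and only if the first Betti number $b_1(M)$ vanishes. Indeed, if $b_1(M)>0$, then the infimum is zero and is attained by any closed form that is not exact. For the converse see Lemma \ref{hodge}.

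We denote by $\Sph^3_+$ the closed hemisphere, which is conformally equivalent to the closed unit ball in $\R^3$. Here is our main result.

\begin{theorem}\label{main}
Assume that $S(M)>0$, and let $(A_n)\subset\mathcal Y(M)$ be a minimizing sequence for $S(M)$ with $\|A_n\|_3=\tn{A_n}_3=1$. Then there are conformal diffeomorphisms $T_n$ of $M$ such that a subsequence of $(T_n^*A_n)$ converges in $\mathcal Y(M)$ to a minimizer. If $M$ is conformally equivalent neither to $\Sph^3$ nor to $\Sph^3_+$, one can take $T_n=\mathrm{id}$.

In particular, $S(M)$ is attained for every $M$.
\end{theorem}

The condition $\|A_n\|_3=\tn{A_n}_3$ only fixes the gauge. It is the weak form of $d^*(|A_n|A_n)=0$, together with the vanishing of the normal component on $\partial M$. The case $M=\Sph^3$ is the theorem of \cite{FrLo1}. The other cases rest on the following comparison theorem.

\begin{theorem}\label{comparison}
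One has $S(M)\leq S(\Sph^3)$, with equality if and only if $M$ is conformally equivalent to $\Sph^3$. If $\partial M\neq\emptyset$, then $S(M)\leq S(\Sph^3_+)$, with equality if and only if $M$ is conformally equivalent to $\Sph^3_+$.
\end{theorem}

For instance, let $\Omega\subset\R^3$ be a smooth, bounded, simply connected domain. Then \eqref{eq:intro}, with the norms taken over $\Omega$, has an optimizer, and its best constant is largest exactly when $\Omega$ is a ball. (The last assertion uses Liouville's theorem on conformal maps.) Moreover, the field $b$ in Lemma \ref{el} below is a nontrivial weak solution of the critical problem
$$
\nabla\wedge\big(|\nabla\wedge b|^{-1/2}\nabla\wedge b\big)=|b|b\quad\text{in }\Omega,
\qquad b\ \text{ normal to }\partial\Omega .
$$

Our compactness argument also gives the Euclidean extension suggested in \cite{FrLo1}. Let $1\leq k\leq m-1$, $1<p<m$ and $q=mp/(m-p)$. For a $k$-form $A\in L^q$ on $\R^m$ let $\tn{A}_q$ be the infimum of $\|A-d\phi\|_q$ over all $(k-1)$-forms $\phi$ with $\nabla\phi\in L^q$. Let $S_{m,k,p}$ be the infimum of $\|dA\|_p/\tn{A}_q$ over all $A\in L^q$ with $0\not\equiv dA\in L^p$.

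\begin{theorem}\label{forms}
Let $(A_n)$ be a minimizing sequence for $S_{m,k,p}$ with $\|A_n\|_q=\tn{A_n}_q=1$. Then there are $\lambda_n>0$ and $x_n\in\R^m$ such that, along a subsequence, the forms $\lambda_n^{m/q}A_n(\lambda_n(x-x_n))$ converge in $L^q$ to a minimizer and their differentials converge in $L^p$.
\end{theorem}

The case $m=3$, $k=1$ is the result of \cite{MeSz2}.

Let us discuss the proofs of Theorems \ref{main} and \ref{comparison}. The overall scheme is that of the Yamabe problem, as solved by Aubin \cite{Au} and Schoen \cite{Sc} and extended to manifolds with boundary by Escobar \cite{Es}: a strict inequality between $S(M)$ and the constant of a model space prevents concentration. We prove this implication by writing the seminorm as a supremum. The problem then becomes bilinear and is accessible to Lions's method \cite{Lio}, in the form of a div-curl lemma with concentration (compare \cite{BrCaMu}). The nonlinear Rellich--Kondrachov theorem of \cite{FrLo1} is not needed.

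The real difficulty is the strict inequality. In the Yamabe problem one transplants an explicit optimizer and corrects it with the Green's function of a linear operator. Here the optimizer is unknown, the correction solves a quasilinear system, and on the hemisphere even existence has to be proved first. We proceed in two steps.

First, we blow up $M$ at an interior point or at an umbilic boundary point, and we ask how much energy it costs to drive a constant magnetic field through the resulting asymptotically flat manifold. We show that the costs for three orthogonal directions, measured relative to flat space, have a negative sum unless $M$ is the model space. The mechanism is the one behind the cube inequalities of Besicovitch \cite{Be} and Derrick \cite{De}. We apply it to $3$-harmonic coordinates, whose role in conformal geometry was studied by Liimatainen and Salo \cite{LiSa}. Asymptotically linear harmonic functions are used in a related spirit, for the ADM mass, in \cite{BKKS}.

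Second, we insert a small copy of $M$ into the model space and average over all rotations of the unknown optimizer. The terms that are linear in the perturbation of the metric cancel. In the boundary case, a Pohozaev identity shows that the tangential and normal fields of the optimizer carry weights in the ratio $2:1$, which is exactly the ratio that the first step requires.

We do not determine $S(\Sph^3)$, $S(\Sph^3_+)$ or their optimizers. Our results on manifolds are restricted to dimension three and to the conformally invariant exponent.

\section{Some preliminary results}

From now on we assume that $b_1(M)=0$. We use the following standard consequence of the $L^p$ Hodge decomposition and Gaffney's inequality on manifolds with boundary; see \cite{IwScSt}.

\begin{lemma}\label{hodge}
Every $A\in\mathcal Y(M)$ can be written as $A=\tilde A+d\phi$ with $\phi\in W^{1,3}(M)$ and $\|\tilde A\|_{W^{1,3/2}}\lesssim\|dA\|_{3/2}$.
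\end{lemma}

Since $W^{1,3/2}\subset L^3$, this implies $S(M)>0$. We put $K(M):=S(M)^{-2/3}$ and
$$
\mathcal G(M):=\Big\{G\in L^{3/2}(\Lambda^2M):\ \int_Md\phi\wedge G=0\ \text{ for all }\phi\in W^{1,3}(M)\Big\}.
$$
By convexity, every gauge class has a unique element $A$ with $\|A\|_3=\tn{A}_3$, and this element is characterized by $|A|*A\in\mathcal G(M)$. Here $*$ is the Hodge star, so that $A\wedge*A=|A|^2\,dv$. It follows that $K(M)$ is the best constant in
\begin{equation}\label{eq:bilinear}
\Big|\int_MA\wedge G\Big|\leq K(M)\,\|dA\|_{3/2}\|G\|_{3/2},
\qquad A\in\mathcal Y(M),\ G\in\mathcal G(M).
\end{equation}
By the arithmetic-geometric mean inequality,
\begin{equation}\label{eq:energy}
\int_MA\wedge G\leq K(M)\Big(\frac34\,\mathcal E(A,G)\Big)^{4/3},
\qquad
\mathcal E(A,G):=\frac23\int_M\big(|dA|^{3/2}+|G|^{3/2}\big)\,dv .
\end{equation}

Suppose that $S(M)$ has a minimizer $a$. After changing the gauge and multiplying by a constant, we may assume that
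$$
\|a\|_3=\tn{a}_3
\qquad\text{and}\qquad
\int_M|a|^3\,dv=\int_M|da|^{3/2}\,dv=:\ell .
$$
We then put $b:=|da|^{-1/2}*da$ and call $(a,b)$ an \emph{optimal pair}.

\begin{lemma}\label{el}
For an optimal pair one has $K(M)=\ell^{-1/3}$, $\int_M|b|^3\,dv=\ell$, $da=|b|*b$ and
\begin{equation}\label{eq:el}
\int_Mb\wedge dA=\int_MA\wedge|a|*a\qquad\text{for all }A\in\mathcal Y(M).
\end{equation}
Moreover, $(a,|a|*a)$ gives equality in \eqref{eq:energy}.
\end{lemma}

\begin{proof}
Only \eqref{eq:el} is not immediate. With $G=|a|*a$, the function $A\mapsto K(M)\|dA\|_{3/2}\|G\|_{3/2}-\int A\wedge G$ is nonnegative and vanishes at $a$. We differentiate it there and use $K(M)\|G\|_{3/2}\|da\|_{3/2}^{-1/2}=1$.
\end{proof}

\section{A compactness alternative}

For $x\in M$ we let $M_x=\Sph^3$ if $x$ is an interior point and $M_x=\Sph^3_+$ if $x\in\partial M$.

\begin{proposition}\label{alternative}
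Assume that $K(M)\geq K(M_x)$ for all $x\in M$, and let $(A_n)$ be as in Theorem \ref{main}. Then, along a subsequence, either $(A_n)$ converges in $\mathcal Y(M)$ to a minimizer, or $|dA_n|^{3/2}\,dv\rightharpoonup S(M)\,\delta_x$ for a point $x$ with $K(M_x)=K(M)$.
\end{proposition}

\begin{proof}
We write $K=K(M)$. Let $G_n:=|A_n|*A_n\in\mathcal G(M)$ and let $\tilde A_n$ be as in Lemma \ref{hodge}. Then
$$
\|G_n\|_{3/2}=1,\qquad K\|d\tilde A_n\|_{3/2}\to1,\qquad\int_M\tilde A_n\wedge G_n=1 .
$$
Along a subsequence, $G_n\rightharpoonup G\in\mathcal G(M)$, and $\tilde A_n\to\tilde A$ weakly in $W^{1,3/2}$ and $L^3$ and strongly in $L^{3/2}$. We put $\alpha_n:=\tilde A_n-\tilde A$ and $\Gamma_n:=G_n-G$. We may assume that
$$
|K\,dA_n|^{3/2}\,dv\rightharpoonup\mu,\qquad|G_n|^{3/2}\,dv\rightharpoonup\mu',\qquad\alpha_n\wedge\Gamma_n\rightharpoonup\nu
$$
as measures on $M$. Then $\mu$ and $\mu'$ are probability measures with $\mu\geq|K\,d\tilde A|^{3/2}dv$ and $\mu'\geq|G|^{3/2}dv$, and
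\begin{equation}\label{eq:split}
1=\int_M\tilde A\wedge G+\nu(M).
\end{equation}

We claim that for every $x\in M$ and $\epsilon>0$ there is an open neighborhood $O$ of $x$ such that all Borel sets $U\subset O$ satisfy
\begin{equation}\label{eq:local}
|\nu|(U)\leq(1+\epsilon)\frac{K(M_x)}{K}\Big(\mu(U)^{2/3}+K\|d\tilde A\|_{L^{3/2}(U)}\Big)\Big(\mu'(U)^{2/3}+\|G\|_{L^{3/2}(U)}\Big).
\end{equation}
To see this, we identify a neighborhood $O$ of $x$ with a relatively open subset of $M_x$, in such a way that the two metrics agree at $x$. If $O$ is small, passing from one metric to the other costs only the factor $1+\epsilon$. By outer regularity we may assume that $U$ is open. Let $\chi,\psi\in C_c^\infty(U)$ satisfy $|\chi|,|\psi|\leq1$ and $\psi=1$ on the support of $\chi$. There are $\phi_n\in W^{1,3}(M_x)$ of mean zero such that, on $M_x$,
$$
\|\chi\alpha_n-d\phi_n\|_3\leq K(M_x)\|d(\chi\alpha_n)\|_{3/2}=K(M_x)\|\chi\,d\alpha_n\|_{3/2}+o(1).
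$$
Since $\int_Md(\psi\phi_n)\wedge\Gamma_n=0$, we have
$$
\int_M\chi\alpha_n\wedge\Gamma_n=\int_M(\chi\alpha_n-d\phi_n)\wedge\psi\Gamma_n-\int_M\phi_n\,d\psi\wedge\Gamma_n .
$$
The last integral tends to zero, because $(\phi_n)$ is bounded in $W^{1,3}$, hence relatively compact in $L^3$, and $\Gamma_n\rightharpoonup0$. We apply H\"older's inequality to the other integral, let $n\to\infty$ and take the supremum over $\chi$. This gives \eqref{eq:local}.

In particular, $|\nu|(U)\lesssim(\mu+\mu')(U)^{4/3}$ for $U\subset O$. Let $x_j$, $j\geq1$, be the atoms of $\mu+\mu'$. Their complement can be partitioned into sets of arbitrarily small $(\mu+\mu')$-measure, so $\nu$ vanishes on it. We put $\mu_j:=\mu(\{x_j\})$ and $\mu_j':=\mu'(\{x_j\})$, as well as $\mu_0:=\|K\,d\tilde A\|_{3/2}^{3/2}$ and $\mu_0':=\|G\|_{3/2}^{3/2}$. Then $\sum_{j\geq0}\mu_j\leq1$ and $\sum_{j\geq0}\mu'_j\leq1$. By \eqref{eq:split}, \eqref{eq:bilinear}, \eqref{eq:local} and the Schwarz inequality,
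$$
1\leq(\mu_0\mu_0')^{2/3}+\sum_{j\geq1}\frac{K(M_{x_j})}{K}(\mu_j\mu_j')^{2/3}\leq\max_{j\geq0}(\mu_j\mu_j')^{1/6}.
$$
Thus $\mu_j=\mu_j'=1$ for some $j$. If $j\geq1$, then $K(M_{x_j})=K$ and the second alternative holds. If $j=0$, then $(dA_n)$ and $(G_n)$ converge strongly in $L^{3/2}$ by uniform convexity. Hence $A_n=|G_n|^{-1/2}*G_n$ converges in $L^3$, and the limit is a minimizer.
\end{proof}

\section{Optimal pairs on the sphere and the hemisphere}\label{sec:model}

In this section $M_0$ is $\Sph^3$ or $\Sph^3_+$, and we assume that $(a,b)$ is an optimal pair on $M_0$. Existence will be shown in Section \ref{sec:completion}.

If $M_0=\Sph^3_+$, we extend the pair to $\Sph^3$ by requiring
\begin{equation}\label{eq:parity}
\sigma^*a=a,\qquad\sigma^*b=-b,
\end{equation}
where $\sigma$ is the reflection in the equator. In both cases we then have
\begin{equation}\label{eq:system}
da=|b|*b,\qquad db=|a|*a\qquad\text{in the sense of distributions on }\Sph^3 .
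\end{equation}
Indeed, the second equation follows from \eqref{eq:el}, which holds on each hemisphere if $M_0=\Sph^3_+$. For the first one we have to check that $da$ has no singular part on the equator. We write $a=\tilde a+d\phi$ on $\Sph^3_+$ as in Lemma \ref{hodge}. The even extension of $\phi$ belongs to $W^{1,3}(\Sph^3)$, and the even extension of $\tilde a$ has the same tangential trace from both sides, as required. The system \eqref{eq:system} appears already in \cite[Section 9]{FrLo2}; see also \cite{Me}.

\subsection{Continuity}

We will use the following special case of Sil's nonlinear Stein theorem \cite{Si}. If $1<p<\infty$ and if a one-form $u\in W^{1,p}_\loc$ on $\R^3$ satisfies $d^*(|du|^{p-2}du)\in L^s_\loc$ for some $s>3$, then $du$ is continuous.

\begin{proposition}\label{continuity}
If $a,b\in L^3(\Lambda^1\Sph^3)$ satisfy \eqref{eq:system}, then $a$ and $b$ are continuous.
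\end{proposition}

\begin{proof}
By stereographic projection we obtain vector fields $a,b\in L^3(\R^3,\R^3)$ with $\nabla\wedge a=B:=|b|b$ and $\nabla\wedge b=J:=|a|a$. Note that $B,J\in L^{3/2}\subset\dot H^{-1/2}$. For $t\in\R^3$ let $\delta f:=f(\cdot+t)-f$ and
$$
w:=|a|+|a(\cdot+t)|,\quad w':=|b|+|b(\cdot+t)|,\quad X^2:=\int_{\R^3}\big(w|\delta a|^2+w'|\delta b|^2\big)\,dx<\infty .
$$
We have pointwise $\delta a\cdot\delta J\geq\frac12w|\delta a|^2$ and $|\delta J|\leq w|\delta a|$, and similarly for $b$ and $B$. Since $\delta J$ is divergence free, in $\int\delta a\cdot\delta J\,dx$ we can replace $\delta a$ by its Coulomb gauge $\nabla\wedge(-\Delta)^{-1}\delta B$. The same applies to $\int\delta b\cdot\delta B\,dx$, and Plancherel's theorem gives
\begin{equation}\label{eq:xbound}
X^2\leq4\,\|\delta B\|_{\dot H^{-1/2}}\|\delta J\|_{\dot H^{-1/2}} .
\end{equation}
For $\tau>0$ we have
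$$
\|1_{\{w>\tau\}}\delta J\|_{3/2}\leq\|1_{\{w>\tau\}}w\|_3^{1/2}X,\qquad\|1_{\{w\leq\tau\}}\delta J\|_2\leq\tau^{1/2}X .
$$
Treating the frequencies below and above $\Lambda$ separately, we find
$$
\|\delta J\|_{\dot H^{-1/2}}\leq\Lambda|t|\,\|J\|_{\dot H^{-1/2}}+\Big(C\|1_{\{w>\tau\}}w\|_3^{1/2}+(\tau/\Lambda)^{1/2}\Big)X .
$$
Since $\|1_{\{w>\tau\}}w\|_3\leq4\|1_{\{|a|>\tau/2\}}a\|_3$, we can choose first $\tau$ and then $\Lambda$, independently of $t$, such that the factor in front of $X$ is at most $1/4$. We argue in the same way for $\delta B$ and deduce from \eqref{eq:xbound} that $X\lesssim|t|$.

Because $|\delta(|a|^{1/2}a)|^2\lesssim w|\delta a|^2$, it follows that $|a|^{1/2}a\in H^1\subset L^6$, that is, $J\in L^{9/2}$. The Coulomb gauge $u\in\dot W^{1,3/2}$ of $a$ satisfies $\nabla\wedge(|\nabla\wedge u|^{-1/2}\nabla\wedge u)=J$. By Sil's theorem $B$ is continuous, and therefore so is $b$. By symmetry, $a$ is continuous. Since the pole of the projection was arbitrary, the proof is complete.
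\end{proof}

In particular, the gauge-fixed optimizers of \cite{FrLo1} on $\R^3$ are continuous and satisfy $|A(x)|\lesssim(1+|x|^2)^{-1}$.

\subsection{Averaging over rotations}

Let $\mathsf G$ be the group of orientation preserving isometries of $M_0$, that is, $SO(4)$ or $SO(3)$, and let $dR$ be its normalized Haar measure. We put $a_R:=R^*a$ and $b_R:=R^*b$.

\begin{lemma}\label{isotropy}
At every point of $M_0$ the tensor
$$
\int_{\mathsf G}\big(|a_R|\,a_R\otimes a_R+|b_R|\,b_R\otimes b_R\big)\,dR
$$
is a multiple of the metric. If $M_0=\Sph^3_+$, then $a$ is tangential and $b$ is normal on $\partial M_0$, and
\begin{equation}\label{eq:pohozaev}
\int_{\partial M_0}|a|^3=2\int_{\partial M_0}|b|^3 .
\end{equation}
\end{lemma}

\begin{proof}
On $\Sph^3$ the tensor is invariant under the stabilizer $SO(3)$ of the point, which gives the claim. In the other case we pass conformally to the closed unit ball, on which $\mathsf G$ acts linearly. We have to show that the average $\bar T$ of the continuous trace-free tensor
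$$
T:=|a|\,a\otimes a+|b|\,b\otimes b-\tfrac13\big(|a|^3+|b|^3\big)I
$$
vanishes. Let $\Psi_s$ be the flow of a smooth vector field $Y$ with compact support in the open ball. Pushing $a$ and $G=|a|*a$ forward by $\Psi_s$ preserves $\mathcal Y$, $\mathcal G$ and $\int a\wedge G$. By \eqref{eq:energy} and Lemma \ref{el}, the energy of the transported pair,
$$
\frac23\int\Big(\big|D\Psi_s\,|b|b\big|^{3/2}+\big|D\Psi_s\,|a|a\big|^{3/2}\Big)(\det D\Psi_s)^{-1/2}\,dx,
$$
is minimal at $s=0$. Differentiating, we get $\int T:\nabla Y\,dx=0$. We take $Y=f(|x|)x$, where $f(1)=0$ and $f'\in C_c^\infty(0,1)$ is arbitrary. With $\hat x=x/|x|$ this gives
\begin{equation}\label{eq:radial}
\int_{\{|x|=r\}}T(\hat x,\hat x)=0\qquad\text{for all }0<r\leq1 .
\end{equation}
The tensor $\bar T(x)$ is symmetric, trace-free and invariant under rotations about $\hat x$, so it is a multiple of $3\hat x\otimes\hat x-I$. By \eqref{eq:radial} it vanishes for $x\neq0$, and by continuity everywhere.

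The assertion about the directions of $a$ and $b$ follows from \eqref{eq:parity} and continuity. Thus $T(\hat x,\hat x)=\frac23|b|^3-\frac13|a|^3$ on the boundary, and \eqref{eq:pohozaev} is \eqref{eq:radial} with $r=1$.
\end{proof}

\section{An inequality of positive mass type}\label{sec:mass}

\subsection{Blowing up a point}

We fix a point $x_0\in M$ and treat two cases simultaneously.
\begin{itemize}
\item[(I)] $x_0$ is an interior point, $M_0=\Sph^3$ and $\E=\R^3$.
\item[(II)] $x_0$ is an umbilic point of $\partial M$, $M_0=\Sph^3_+$ and $\E=\R^2\times[0,\infty)$.
\end{itemize}
In case (I) the manifold is allowed to have a boundary. If $\partial M\neq\emptyset$, then a point as in (II) exists. Indeed, by Poincar\'e--Lefschetz duality $b_1(\partial M)\leq2b_1(M)=0$, so every boundary component is a sphere. Without umbilic points the principal directions would define a line field on it, which is impossible.

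There are coordinates $x\in\E$ centered at $x_0$ in which the metric is conformal to $\delta+O(|x|^2)$, where $\delta$ is the Euclidean metric. In case (I) we take normal coordinates. In case (II) we first change the metric conformally so that the mean curvature, and hence the second fundamental form, vanishes at $x_0$, and then take Fermi coordinates.

Let $N:=M\setminus\{x_0\}$ and $y:=x/|x|^2$. After a dilation and possibly a reflection in $x_1$, the chart $y$ is positively oriented and covers a neighborhood of $\{y\in\E:|y|\geq1\}$. We call the latter set the end of $N$. We equip $N$ with a metric $g$ in the given conformal class such that $\det g=1$ on the end. There we have
\begin{equation}\label{eq:metric}
g=\delta+h+O(|y|^{-4}),\qquad h=O(|y|^{-2}),\qquad\operatorname{tr}_\delta h=0 .
\end{equation}
We set $h=0$ on the rest of $N$.

Let $\zeta$ be a smooth nondecreasing function with $\zeta=0$ on $[0,3/2]$ and $\zeta=1$ on $[2,\infty)$. We define $\Phi:N\to\E$ by $\Phi(y)=\zeta(|y|)y$ on the end and $\Phi=0$ elsewhere. For a unit vector $e\in\R^3$ let
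$$
\omega_e:=\Phi^*(e\cdot dy),\qquad\Omega_e:=\Phi^*(\iota_e\,dy_1\wedge dy_2\wedge dy_3),\qquad\Theta:=\Phi^*(dy_1\wedge dy_2\wedge dy_3),
$$
so that $\omega_e\wedge\Omega_e=\Theta$. For $|y|\geq2$ we have $|\omega_e|^2=g^{-1}(e,e)$ and $|\Omega_e|^2=g(e,e)$, and therefore
\begin{equation}\label{eq:expansion}
\tfrac13|\omega_e|^3=\tfrac13-\tfrac12h(e,e)+O(|y|^{-4}),\qquad
\tfrac23|\Omega_e|^{3/2}=\tfrac23+\tfrac12h(e,e)+O(|y|^{-4}).
\end{equation}

Let $\mathcal D$ be the space of smooth one-forms with compact support in $N$, and let $\mathcal D_0\subset\mathcal D$ consist of those whose support does not meet $\partial N$. For $\gamma\in\mathcal D$ we define the renormalized energy
$$
\mathcal J_e(\gamma):=\int_N\Big[\tfrac23|\Omega_e+d\gamma|^{3/2}\,dv-\tfrac23\Theta-\tfrac12h(e,e)\,dv\Big].
$$
By \eqref{eq:expansion} the bracket is integrable, and $\mathcal J_e(\gamma)$ is continuous in $e$. By a \emph{frame} we mean a positively oriented orthonormal basis $(e_1,e_2,e_3)$ of $\R^3$, where in case (II) we require $e_3=(0,0,1)$.

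\begin{proposition}\label{mass}
Assume that $M$ is not conformally equivalent to $M_0$. Then for every frame there are $\gamma_1,\gamma_2\in\mathcal D_0$ and $\gamma_3\in\mathcal D$ such that
$$
\mathcal J_{e_1}(\gamma_1)+\mathcal J_{e_2}(\gamma_2)+\mathcal J_{e_3}(\gamma_3)<0 .
$$
\end{proposition}

\subsection{Proof of Proposition \ref{mass}}

We write $\omega_i=\omega_{e_i}$ and $\Omega_i=\Omega_{e_i}$, and we put $\mathcal D_1=\mathcal D_2=\mathcal D_0$ and $\mathcal D_3=\mathcal D$.

\emph{Step 1. Closed forms.} Let
$$
Z_i:=\Big\{\xi\in(L^2\cap L^3)(\Lambda^1N):\ \int_N\xi\wedge d\gamma=0\ \text{ for all }\gamma\in\mathcal D_i\Big\}.
$$
By Stokes' theorem we also have $\int_N\omega_i\wedge d\gamma=0$ for $\gamma\in\mathcal D_i$. For $i=3$ this uses that $e_3\cdot\Phi=0$ on $\partial N$.

Every $\xi\in Z_i$ is closed. Since $b_1(N)=b_1(M)=0$, we have $\xi=dw$ with $w\in W^{1,3}_\loc(N)$. By Sobolev's inequality on the end we may assume that $w\in L^6(N)$. For $s=2,3$ and $L\geq1$, H\"older's inequality gives
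$$
L^{-1}\|w\|_{L^s(\{L<|y|<2L\})}\lesssim\|w\|_{L^6(\{|y|>L\})},
$$
which tends to zero as $L\to\infty$. Cutting off and smoothing, we see that $\xi$ is a limit in $L^2\cap L^3$ of differentials of smooth functions with compact support in $N$. (These functions need not vanish on $\partial N$.)

As a consequence, for any $\xi_i\in Z_i$,
\begin{equation}\label{eq:null}
\int_N\big(\xi_1\wedge\xi_2\wedge\omega_3+\xi_1\wedge\omega_2\wedge\xi_3+\omega_1\wedge\xi_2\wedge\xi_3+\xi_1\wedge\xi_2\wedge\xi_3\big)=0 .
\end{equation}
Indeed, the $\omega_i$ are bounded, so we may replace $\xi_1$ and $\xi_2$ by their approximations. Each term then has the form $d\gamma\wedge\omega_3$ or $d\gamma\wedge\xi_3$ with $\gamma\in\mathcal D$.

\emph{Step 2. $3$-harmonic coordinates.} On $Z_i$ we consider
$$
\mathcal I_i(\xi):=\int_N\Big[\tfrac13|\omega_i+\xi|^3\,dv-\tfrac13\Theta-\xi\wedge\Omega_i+\tfrac12h(e_i,e_i)\,dv\Big].
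$$
By \eqref{eq:expansion} the bracket is integrable for $\xi=0$. Moreover,
$$
\mathcal I_i(\xi)-\mathcal I_i(0)=\frac13\int_N\big(|\omega_i+\xi|^3-|\omega_i|^3-3|\omega_i|\langle\omega_i,\xi\rangle\big)\,dv+\int_N\xi\wedge\big(|\omega_i|*\omega_i-\Omega_i\big).
$$
The first integrand on the right is comparable to $|\omega_i||\xi|^2+|\xi|^3$. We have $|\omega_i|\to1$ at infinity, and $|\omega_i|*\omega_i-\Omega_i=O(|y|^{-2})$ belongs to $L^2$. Hence $\mathcal I_i$ is convex, continuous and coercive on the reflexive space $Z_i$, and it has a minimizer $\xi_i$. We put
$$
\alpha_i:=\omega_i+\xi_i,\qquad\Xi_i:=|\alpha_i|*\alpha_i-\Omega_i\in L^2+L^{3/2}.
$$
The Euler--Lagrange equation says that $\int_N\xi\wedge\Xi_i=0$ for all $\xi\in Z_i$. The dual of $L^2+L^{3/2}$ is $L^2\cap L^3$, and $Z_i$ is the annihilator of $d\mathcal D_i$. By the Hahn--Banach theorem, $\Xi_i$ therefore lies in the closure of $d\mathcal D_i$ in $L^2+L^{3/2}$.

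\emph{Step 3. Duality.} We claim that
\begin{equation}\label{eq:duality}
\inf_{\gamma\in\mathcal D_i}\mathcal J_{e_i}(\gamma)=-\mathcal I_i(\xi_i).
\end{equation}
Let $\gamma\in\mathcal D_i$ and $B=\Omega_i+d\gamma$. We have $\alpha_i\wedge B=\Theta+\xi_i\wedge\Omega_i+\alpha_i\wedge d\gamma$, and the last term has integral zero. Thus
$$
\mathcal I_i(\xi_i)+\mathcal J_{e_i}(\gamma)=\int_N\Big[\tfrac13|\alpha_i|^3\,dv+\tfrac23|B|^{3/2}\,dv-\alpha_i\wedge B\Big].
$$
The integrand is the remainder in the first order Taylor expansion of $B\mapsto\frac23|B|^{3/2}$ at $|\alpha_i|*\alpha_i$. It is nonnegative and bounded by a constant times
$$
\min\big\{|D|^{3/2},\,|\alpha_i|^{-1}|D|^2\big\},\qquad D:=d\gamma-\Xi_i .
$$
By Step 2 we can let $D\to0$ in $L^2+L^{3/2}$. The set $\{|\alpha_i|<1/2\}$ has finite volume, so on this set $D\to0$ in $L^{3/2}$. On its complement the minimum is $\lesssim|D'|^2+|D''|^{3/2}$ for any decomposition $D=D'+D''$. Hence the integral tends to zero, which proves \eqref{eq:duality}.

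\emph{Step 4. The sign.} We add the three functionals. The terms with $h$ cancel, because $h$ is trace-free. Since $\Omega_1=\omega_2\wedge\omega_3$, and cyclically, the form $\alpha_1\wedge\alpha_2\wedge\alpha_3$ is the sum of $\Theta+\sum_i\xi_i\wedge\Omega_i$ and the integrand in \eqref{eq:null}. Therefore
\begin{equation}\label{eq:besicovitch}
\sum_{i=1}^3\mathcal I_i(\xi_i)=\int_N\Big[\tfrac13\big(|\alpha_1|^3+|\alpha_2|^3+|\alpha_3|^3\big)\,dv-\alpha_1\wedge\alpha_2\wedge\alpha_3\Big].
\end{equation}
The integrand is nonnegative by Hadamard's inequality and the arithmetic-geometric mean inequality. In view of \eqref{eq:duality}, it remains to show that if \eqref{eq:besicovitch} vanishes, then $M$ is conformally equivalent to $M_0$.

\emph{Step 5. The case of equality.} We write $\alpha_i=du_i$ and $U=(u_1,u_2,u_3)\in W^{1,3}_\loc(N,\R^3)$. If \eqref{eq:besicovitch} vanishes, then almost everywhere the $\alpha_i$ are orthogonal and of equal length, and the Jacobian of $U$ is nonnegative. In other words, $U$ is $1$-quasiregular. It is not constant, since $\alpha_i\notin L^3(N)$. A nonconstant $1$-quasiregular map between smooth Riemannian manifolds of the same dimension $\geq3$, with connected domain, is a smooth conformal local diffeomorphism; see \cite{LiSa} and the references therein. We apply this in the interior of $N$.

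It follows that the Cotton tensor vanishes there and hence, by continuity, on all of $M$. By the Weyl--Schouten theorem every point of $M$ has a neighborhood with a smooth conformal embedding into $\R^3$. This includes boundary points, since the embedding is obtained by solving completely integrable first order systems, and these can be integrated along the rays of a coordinate half-ball. By Liouville's theorem, $U$ is locally the composition of such an embedding with a M\"obius transformation. Thus $U$ extends to a smooth conformal immersion
$$
U:M\to\R^3\cup\{\infty\}=\Sph^3 .
$$
The conformally invariant integral $\int|dU|^3\,dv$, taken with the Euclidean metric in the target, diverges near a point if and only if that point is mapped to $\infty$. Hence $U^{-1}(\infty)=\{x_0\}$.

Since $\int_N\alpha_3\wedge d\gamma=0$ for all $\gamma\in\mathcal D$, the function $u_3$ is locally constant on $\partial N$. A component of $\partial M$ that does not contain $x_0$ would thus be a closed surface immersed in a plane, which is impossible. In case (I) we conclude that $M$ is closed. Then $U$ is a covering of $\Sph^3$, and hence a diffeomorphism.

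In case (II), $\partial M$ is connected and $U$ maps it into a two-sphere $\Sigma$, which consists of a plane and $\infty$. The map $\partial M\to\Sigma$ is a covering and thus bijective. On each of the two components of $\Sph^3\setminus\Sigma$ the number of preimages under $U$ is constant. Points close to $\infty$ have all their preimages in a small neighborhood of $x_0$, which $U$ maps diffeomorphically onto a one-sided neighborhood of $\infty$. So the two numbers are $1$ and $0$. Since $U$ is open in the interior of $M$, it follows that no interior point is mapped to $\Sigma$. Therefore $U$ is a conformal diffeomorphism onto a closed hemisphere. \qed

\section{Construction of trial fields}

We keep the notation of Section \ref{sec:mass} and now combine Proposition \ref{mass} with the results of Section \ref{sec:model}.

\begin{proposition}\label{strict}
Assume that $M$ is not conformally equivalent to $M_0$ and that there is an optimal pair $(a,b)$ on $M_0$. In case (II) assume also that $a\not\equiv0$ on $\partial M_0$. Then $K(M)>K(M_0)$.
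\end{proposition}

\begin{proof}
We identify $M_0$ with $\E\cup\{\infty\}$ by an orientation preserving stereographic projection, and we denote the variable in $\E$ by $z$. From now on $a_R$ and $b_R$ are measured in the Euclidean metric. They are jointly continuous in $(R,z)$ and bounded by a constant times $(1+|z|^2)^{-1}$. By Lemma \ref{isotropy}, for every $z\in\E$ and every trace-free symmetric matrix $H$,
\begin{equation}\label{eq:cancel}
\int_{\mathsf G}\big(|a_R|\,H(a_R,a_R)+|b_R|\,H(b_R,b_R)\big)(z)\,dR=0 .
\end{equation}

\emph{Step 1. The average gain.} The set of frames is compact, and for fixed $\gamma_i$ the inequality in Proposition \ref{mass} is an open condition on the frame. Hence there are finite sets $\mathcal F_0\subset\mathcal D_0$ and $\mathcal F\subset\mathcal D$, with $\mathcal F_0\subset\mathcal F$ and both invariant under $\gamma\mapsto-\gamma$, such that
$$
j_0(e):=\min_{\gamma\in\mathcal F_0}\mathcal J_e(\gamma),\qquad j(e):=\min_{\gamma\in\mathcal F}\mathcal J_e(\gamma)
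$$
satisfy
\begin{equation}\label{eq:frames}
j_0(e_1)+j_0(e_2)+j(e_3)<0\qquad\text{for every frame.}
\end{equation}
The functions $j\leq j_0$ are continuous and even. We extend them to $\R^3$ as positively homogeneous functions of degree three, and we claim that
\begin{equation}\label{eq:kappa}
\kappa:=-\int_{\mathsf G}\big(j_0(a_R(0))+j(b_R(0))\big)\,dR>0 .
\end{equation}

In case (I) the distributions of $a_R(0)$ and $b_R(0)$ are rotation invariant. Since $\|a\|_3=\|b\|_3$, we have $\int|a_R(0)|^3\,dR=\int|b_R(0)|^3\,dR=:c>0$. Denoting averages over the unit sphere by a bar, we obtain from $j\leq j_0$ and \eqref{eq:frames}
$$
-\kappa=c\,(\bar j_0+\bar j)\leq\tfrac23c\,(2\bar j_0+\bar j)<0 .
$$
In case (II) the vector $b_R(0)$ is parallel to $e_3$. The vector $a_R(0)$ is orthogonal to $e_3$, and its distribution is invariant under rotations about $e_3$. By \eqref{eq:pohozaev} and our assumption, $\int|a_R(0)|^3\,dR=2\int|b_R(0)|^3\,dR=:2c>0$. If the bar now denotes the average over the horizontal unit circle, then \eqref{eq:frames} gives
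$$
-\kappa=c\,\big(2\bar j_0+j(e_3)\big)<0 .
$$

\emph{Step 2. The trial fields.} For $\epsilon>0$ the map $\Phi_\epsilon:=\epsilon\Phi$ extends to a smooth map $M\to M_0$ with $\Phi_\epsilon(x_0)=\infty$. Given $R\in\mathsf G$, let $\gamma\in\mathcal F$ attain the minimum $j$ for the direction of $b_R(0)$, and let $\gamma_0\in\mathcal F_0$ attain the minimum $j_0$ for the direction of $a_R(0)$. If one of these vectors vanishes, we assign to it an arbitrary direction. These choices can be made measurably in $R$. We set
$$
A:=\Phi_\epsilon^*a_R+\epsilon^2|b_R(0)|^2\gamma,\qquad
A':=\Phi_\epsilon^*b_R+\epsilon^2|a_R(0)|^2\gamma_0,\qquad G:=dA' .
$$
By Proposition \ref{continuity}, the forms $a_R$ and $b_R$ can be approximated on $\Sph^3$ by smooth forms, uniformly and together with their differentials. In case (II) we can do this preserving \eqref{eq:parity}. Hence $d$ commutes with the pullbacks above, $A\in\mathcal Y(M)$, and we may apply Stokes' theorem. The tangential part of $A'$ vanishes on $\partial M$. In case (I) this holds because $\Phi_\epsilon$ is constant near $\partial M$. In case (II) it holds because $\Phi_\epsilon(\partial M)\subset\partial M_0$, where $b_R$ is normal. Therefore $G\in\mathcal G(M)$.

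The map $\Phi_\epsilon$ is an orientation preserving diffeomorphism from $\{\Phi\neq0\}$ onto $\E\setminus\{0\}$, and its differential vanishes on the rest of $N$. Thus $\int_M\Phi_\epsilon^*(a_R\wedge db_R)=\ell$. On compact subsets of $N$ the forms $\Phi_\epsilon^*da_R$ and $\Phi_\epsilon^*db_R$ are $O(\epsilon^2)$. Moreover, $\int\Phi_\epsilon^*a_R\wedge d\gamma_0=\int\Phi_\epsilon^*da_R\wedge\gamma_0$. Consequently, uniformly in $R$,
\begin{equation}\label{eq:pairing}
\int_MA\wedge G=\ell+O(\epsilon^4).
\end{equation}

\emph{Step 3. The energy.} By conformal invariance we may compute $\mathcal E(A,G)$ in the metric $g$ on $N$. Let $L\geq2$ be so large that all forms in $\mathcal F$ vanish for $|y|\geq L$, and let $N_L:=N\setminus\{|y|>L\}$. In what follows the constants in $O(\cdot)$ do not depend on $L$, $\epsilon$ or $R$. The symbol $o(1)$ refers to $\epsilon\to0$ with $L$ fixed, uniformly in $R$.

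On the compact set $N_L$ we have $\epsilon^{-2}dA\to|b_R(0)|^2(\Omega_e+d\gamma)$ uniformly, where $e$ is the direction of $b_R(0)$. Also, $\int_{N_L}\Theta$ is the volume of $\{z\in\E:|z|\leq L\}$, and by \eqref{eq:expansion} the region $|y|>L$ contributes $O(L^{-1})$ to $\mathcal J_e(\gamma)$. With the trace-free matrix $H_L:=\int_{N_L}h\,dv$ we thus obtain
\begin{align}
\frac23\int_{N_L}|dA|^{3/2}\,dv&=\frac23\int_{\{|z|\leq\epsilon L\}}|b_R|^3\,dz\label{eq:inner}\\
&\quad+\epsilon^3\Big(j(b_R(0))+\tfrac12\big(|b_R|\,H_L(b_R,b_R)\big)(0)+O(L^{-1})+o(1)\Big).\notag
\end{align}
For $|y|>L$ we substitute $z=\epsilon y$ and find $|dA|^{3/2}\,dv=|b_R|^{3/2}\,g_{z/\epsilon}(b_R,b_R)^{3/4}\,dz$. We insert \eqref{eq:metric} and use that $b_R$ is bounded and that $\int_{\{|z|>\epsilon L\}}|z/\epsilon|^{-4}\,dz=O(\epsilon^3L^{-1})$. This gives
\begin{equation}\label{eq:outer}
\frac23\int_{N\setminus N_L}|dA|^{3/2}\,dv=\int_{\{|z|>\epsilon L\}}\Big(\tfrac23|b_R|^3+\tfrac12|b_R|\,h_{z/\epsilon}(b_R,b_R)\Big)\,dz+O(\epsilon^3L^{-1}).
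\end{equation}
Formulas \eqref{eq:inner} and \eqref{eq:outer} also hold with $dA$, $b_R$, $j$ replaced by $G$, $a_R$, $j_0$. We add the four formulas and integrate over $R$. By \eqref{eq:cancel} all terms containing $H_L$ or $h$ cancel, and we arrive at
$$
\int_{\mathsf G}\mathcal E(A,G)\,dR=\frac43\,\ell-\epsilon^3\big(\kappa+O(L^{-1})+o(1)\big).
$$
We now fix $L$ sufficiently large. By \eqref{eq:kappa}, for every small $\epsilon$ there is an $R$ with $\frac34\mathcal E(A,G)\leq\ell-\frac12\kappa\epsilon^3$. From \eqref{eq:energy} and \eqref{eq:pairing} we conclude that, for small $\epsilon$,
$$
K(M)\geq\frac{\ell+O(\epsilon^4)}{(\ell-\frac12\kappa\epsilon^3)^{4/3}}>\ell^{-1/3}=K(M_0).
$$
This proves the proposition.
\end{proof}

\section{Completion of the proof}\label{sec:completion}

We now prove Theorems \ref{main} and \ref{comparison}. If $b_1(M)>0$, then $S(M)=0$ and there is nothing to show, so we continue to assume $b_1(M)=0$. Each of the following steps uses the previous ones.

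\emph{The sphere.} This case is the theorem of \cite{FrLo1}, and it also follows from Proposition \ref{alternative}. Indeed, by Hersch's lemma \cite{He} there are conformal diffeomorphisms $T_n$ of $\Sph^3\subset\R^4$ such that the measures $|dT_n^*A_n|^{3/2}\,dv$ have their center of mass at the origin. They cannot converge to a point mass on $\Sph^3$, so the first alternative holds for $(T_n^*A_n)$.

\emph{Comparison with the sphere.} Since there is an optimal pair on $\Sph^3$, case (I) of Proposition \ref{strict} shows that $K(M)>K(\Sph^3)$ unless $M$ is conformally equivalent to $\Sph^3$. This is the first assertion of Theorem \ref{comparison}. In particular,
\begin{equation}\label{eq:hemi}
K(\Sph^3_+)>K(\Sph^3).
\end{equation}

\emph{The hemisphere.} We work on the closed unit ball. By \eqref{eq:hemi}, Proposition \ref{alternative} applies, and concentration can occur only at a boundary point. For $|v|<1$ let $\tau_v$ be the hyperbolic translation of the ball that maps $0$ to $v$. As $v$ tends to a point of the unit sphere, $\tau_v(x)$ tends to the same point for every $|x|<1$. Hence, for an absolutely continuous probability measure $\mu$, the map $v\mapsto\int\tau_v\,d\mu$ extends continuously to the closed ball and is the identity on the boundary. By Brouwer's theorem it has a zero. So we can again choose $T_n$ such that $|dT_n^*A_n|^{3/2}\,dx$ has its center of mass at the origin. This excludes concentration at the boundary and proves Theorem \ref{main} for $\Sph^3_+$.

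\emph{Comparison with the hemisphere.} Let $(a,b)$ be an optimal pair on $\Sph^3_+$. It is continuous by Proposition \ref{continuity}. Suppose that $a\equiv0$ on the equator. Then the extension $\bar a$ of $a$ by zero belongs to $\mathcal Y(\Sph^3)$ and satisfies $\|d\bar a\|_{3/2}=\|da\|_{3/2}$. Restricting gauge functions to the hemisphere, we see that $\tn{\bar a}_3\geq\tn{a}_3$. This gives $K(\Sph^3)\geq K(\Sph^3_+)$, which contradicts \eqref{eq:hemi}. Thus case (II) of Proposition \ref{strict} applies, and $K(M)>K(\Sph^3_+)$ for every $M$ with nonempty boundary that is not conformally equivalent to $\Sph^3_+$. This completes the proof of Theorem \ref{comparison}.

\emph{All other manifolds.} If $M$ is conformally equivalent neither to $\Sph^3$ nor to $\Sph^3_+$, we have shown that $K(M)>K(M_x)$ for all $x\in M$. The second alternative in Proposition \ref{alternative} is then impossible, and Theorem \ref{main} follows. \qed

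\section{Proof of Theorem \ref{forms}}

We use two known facts. First, by the Helmholtz decomposition and Calder\'on--Zygmund theory, a $k$-form $A\in L^q$ with $dA\in L^p$ can be written as $A=\tilde A+d\phi$ with
$$
d^*\tilde A=0,\qquad\|\tilde A\|_q+\|\nabla\tilde A\|_p\lesssim\|dA\|_p,\qquad\|\nabla\phi\|_q\lesssim\|A\|_q .
$$
In particular, $K:=S_{m,k,p}^{-1}<\infty$, and every closed $k$-form $Z\in L^q$ equals $d\phi$ with $\|\nabla\phi\|_q\lesssim\|Z\|_q$. Second, a bounded sequence in $\dot W^{1,p}(\R^m)$ that does not tend to zero in $L^q$ has, after suitable translations and dilations, a subsequence with a nonzero weak limit. This is a theorem of Solimini \cite{So}, which is used for the same purpose in \cite{MeSz2}.

Let $G_n:=|A_n|^{q-2}*A_n$. Then $\|G_n\|_{q'}=1$, one has $\int d\phi\wedge G_n=0$ whenever $\nabla\phi\in L^q$, and $\int\tilde A_n\wedge G_n=1$. Since $\|\tilde A_n\|_q\geq1$, we may assume after translations and dilations that $\tilde A_n\rightharpoonup\tilde A\not\equiv0$ in $\dot W^{1,p}$ and $G_n\rightharpoonup G$ in $L^{q'}$. As $\tilde A\in L^q$ is coclosed, we have $d\tilde A\not\equiv0$.

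We put $\alpha_n=\tilde A_n-\tilde A$ and $\Gamma_n=G_n-G$. Along a subsequence, let $\mu$, $\mu'$ and $\nu$ be the weak limits of $|K\,dA_n|^p\,dx$, $|G_n|^{q'}dx$ and $\alpha_n\wedge\Gamma_n$ as measures on the compact space $\R^m\cup\{\infty\}$. Then $1=\int\tilde A\wedge G+\nu(\R^m\cup\{\infty\})$.

We repeat the proof of \eqref{eq:local} with smooth functions $\chi$ and $\psi$ that are constant near $\infty$. Since $d\chi$ has compact support in $\R^m$, we have $d\chi\wedge\alpha_n\to0$ in $L^p$. So there are $(k-1)$-forms $\phi_n$ with
$$
\|\chi\alpha_n-d\phi_n\|_q\leq K\|\chi\,d\alpha_n\|_p+o(1)\qquad\text{and}\qquad\|\nabla\phi_n\|_q\lesssim1 .
$$
After subtracting constants, $(\phi_n)$ is relatively compact in $L^q_\loc$. Since $d\psi$ has compact support, we have $\nabla(\psi\phi_n)\in L^q$ and $\int d\psi\wedge\phi_n\wedge\Gamma_n\to0$. As before we obtain, for all Borel sets $U\subset\R^m\cup\{\infty\}$,
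$$
|\nu|(U)\leq\Big(\mu(U)^{1/p}+K\|d\tilde A\|_{L^p(U)}\Big)\Big(\mu'(U)^{1/q'}+\|G\|_{L^{q'}(U)}\Big).
$$
Because $1/p+1/q'=1+1/m>1$, the measure $\nu$ is carried by the atoms of $\mu+\mu'$. Let $\mu_j$ and $\mu_j'$, $j\geq1$, be the masses of these atoms, and let $\mu_0=\|K\,d\tilde A\|_p^p>0$ and $\mu_0'=\|G\|_{q'}^{q'}$. Both sequences have sum at most one, so H\"older's inequality gives
$$
1\leq\sum_{j\geq0}\mu_j^{1/p}(\mu_j')^{1/q'}\leq\Big(\max_{j\geq0}\mu_j\Big)^{1/m}\sum_{j\geq0}\mu_j^{1/q}(\mu_j')^{1/q'}\leq\Big(\max_{j\geq0}\mu_j\Big)^{1/m}.
$$
Since $\mu_0>0$, this forces $\mu_0=1$, and then $\mu_0'=1$. By uniform convexity, $(dA_n)$ converges in $L^p$ and $(G_n)$ converges in $L^{q'}$. The latter implies that $(A_n)$ converges in $L^q$, and the limit is a minimizer. \qed

\end{document}
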